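\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{Theoremx}{Theorem}
\renewcommand{\theTheoremx}{\Alph{Theoremx}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}

\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\add}{\operatorname{add}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fr}{\mathfrak{r}}

\begin{document}
\title{Two theorems about finite Cohen-Macaulay type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a complete Cohen-Macaulay local ring of finite Cohen-Macaulay type and dimension $d\geq 2$, with algebraically closed residue field of characteristic $0$. We prove that $R$ has rational singularities, which answers a question of Eisenbud and Herzog. We also classify these rings when $d\geq 4$ is even: they are the regular rings and the simple hypersurface singularities. In odd dimensions we classify those that are $\mathbb{Q}$-Gorenstein. The proofs use strong $F$-regularity and torsion in the divisor class group.
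\end{abstract}

\maketitle

\section{Introduction}

Let $(R,\fm,k)$ be a complete Cohen-Macaulay local ring of dimension $d\geq 2$. One says that $R$ has \emph{finite Cohen-Macaulay type} if it has only finitely many indecomposable maximal Cohen-Macaulay (MCM) modules up to isomorphism. Suppose that $k$ is algebraically closed of characteristic $0$. The singular Gorenstein rings of finite Cohen-Macaulay type are then the simple, or ADE, hypersurfaces \cite{Her,BGS,Kno}, and the $2$-dimensional ones are the quotient singularities \cite{Her,AusRat,Esn}. In dimension at least $3$ just two non-Gorenstein examples are known, both found by Auslander and Reiten \cite{AR}. They are the Veronese ring $k[[x^2,y^2,z^2,xy,xz,yz]]$ and the completed cone over the smooth cubic surface scroll, and both have dimension $3$.

Two problems have remained from that period. The first is to decide whether there are other examples, and in particular whether there is any non-Gorenstein example of dimension at least $4$; see \cite[Chapter~16]{LW}. The answer is known for invariant rings of regular rings and for scrolls \cite{AR}, and for standard graded rings \cite{EH}. The second problem, raised by Eisenbud and Herzog \cite{EH}, is to decide whether finite Cohen-Macaulay type forces rational singularities. We solve the first problem in every even dimension and the second in every dimension. No grading or group action is assumed.

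\begin{Theoremx}\label{A}
Let $(R,\fm,k)$ be a complete Cohen-Macaulay local ring of finite Cohen-Macaulay type and dimension $d\geq 3$, with $k$ algebraically closed. Assume that $k$ has characteristic $0$, or that $R$ is strongly $F$-regular of prime characteristic.
\begin{enumerate}
\item If $d$ is even, then $R$ is a hypersurface.
\item If $R$ is $\mathbb{Q}$-Gorenstein, then $R$ is a hypersurface or $R\cong k[[x^2,y^2,z^2,xy,xz,yz]]$.
\end{enumerate}
\end{Theoremx}

Regular rings are counted as hypersurfaces throughout.

\begin{Theoremx}\label{B}
Let $(R,\fm,k)$ be a complete Cohen-Macaulay local ring of finite Cohen-Macaulay type and dimension $d\geq 2$, with $k$ algebraically closed of characteristic $0$. Then $R$ is the completion of a singularity of strongly $F$-regular type. In particular, $R$ has rational singularities.
\end{Theoremx}

Our starting point is Polstra's article \cite{Pol}. There the torsion divisor classes of a strongly $F$-regular ring are controlled by placing them inside a single MCM module, and the $F$-signature is bounded by showing that the splitting ideals lie deep in the maximal ideal. We pursue both themes for the direct sum $G$ of all indecomposable MCM modules. Theorem~\ref{torsion} shows, in any characteristic, that the rank of $G$ annihilates the canonical class when $d$ is even. Theorem~\ref{Fregular} bounds the splitting ideals in terms of $G$ and leads to Theorem~\ref{B}. In even dimensions the two results together provide a Cohen-Macaulay canonical cover, and Theorem~\ref{cover} determines the rings which have such a cover.

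The classification is not completed here in odd dimensions when the canonical class has infinite order. That case, which contains the cubic scroll, is left as Question~\ref{Q}.

\section{Preliminary results and notation}

Modules are finitely generated, apart from local cohomology modules. We write $\ell(M)$ for length, $\mu(M)$ for the minimal number of generators, and $\add M$ for the class of direct summands of finite direct sums of copies of $M$.

In this section $(R,\fm,k)$ is a complete Cohen-Macaulay local ring of dimension $d\geq 2$ whose punctured spectrum $U$ is regular. Rings of finite Cohen-Macaulay type have this property by a theorem of Auslander \cite{AusIso}, see also \cite{HL}. Such a ring is a normal domain, its MCM modules are locally free on $U$, and the Krull-Schmidt theorem holds for its modules.

Let $\omega\cong R(K)$ be the canonical module. Put $M^*=\Hom_R(M,R)$ and $M^\vee=\Hom_R(M,\omega)$. For a torsion-free module $M$ let $c(M)\in\Cl(R)$ be the class of $(\bigwedge^{\rank M}M)^{**}$. The function $c$ is additive on exact sequences of torsion-free modules, and
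\begin{equation}\label{classes}
c(M^*)=-c(M),\qquad c(M^\vee)=\rank(M)[K]-c(M).
\end{equation}
The ring $R$ is $\mathbb{Q}$-Gorenstein if $[K]$ has finite order.

Two modules are stably isomorphic if they become isomorphic after adding free summands. The $i$th syzygy $\Omega^iM$ is well defined up to stable isomorphism. The next lemma is part of Auslander's construction of almost split sequences \cite{AusIso}, and we include the short proof.

\begin{lemma}\label{duality}
The assignment $D(M)=\Omega^{d-2}(M^*)$ is an additive involution on the stable isomorphism classes of MCM modules. Consequently it permutes the classes of the nonfree indecomposable MCM modules.
\end{lemma}

\begin{proof}
For $d=2$ the first claim says that MCM modules are reflexive, so let $d\geq3$. Choose an exact sequence
\[
0\to N\to F_{d-3}\to\cdots\to F_0\to M^*\to 0
\]
with each $F_i$ free. Since $M^*$ has depth at least $2$, the module $N$ is MCM. For $1\leq i\leq d-2$, restriction to $U$ embeds $\Ext^i_R(M^*,R)$ in $H^i(U,\widetilde M)=H^{i+1}_\fm(M)=0$, because $R$ has depth $d$. Hence the dual sequence
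\[
0\to M\to F_0^*\to\cdots\to F_{d-3}^*\to N^*\to 0
\]
is exact, and $D(N)$ is the class of $M$. The stable classes of MCM modules form a free commutative monoid on the nonfree indecomposables, and an automorphism of such a monoid permutes its basis.
\end{proof}

To reduce to prime characteristic we need a test for finite Cohen-Macaulay type that involves only finitely many equations. The following one is a form of the Auslander correspondence, cf.\ \cite{Iya,Leu}.

\begin{lemma}\label{criterion}
Let $G$ be an MCM module with $R,\omega\in\add G$. Let $\Lambda=\End_R(G)$, and let $\iota\in\Lambda$ be a projection onto a summand $R$ of $G$. Then every MCM module lies in $\add G$ if and only if the following two conditions hold.
\begin{enumerate}
\item The ring $\Lambda$ has finite global dimension.
\item Every right $\Lambda$-module $V$ of finite length with $V\iota=0$ has projective dimension at most $2$.
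\end{enumerate}
\end{lemma}

\begin{proof}
The functor $\Hom_R(G,-)$ identifies $\add G$ with the projective right $\Lambda$-modules, and $\Hom_R(G,N)\iota=N$ for every $R$-module $N$. Thus a projective resolution of a $\Lambda$-module $V$ has the form $\Hom_R(G,G_\bullet)$, where $G_\bullet$ is a resolution of $V\iota$ by modules in $\add G$. The kernel of $G_{d-1}\to G_{d-2}$ is MCM by the depth lemma. If $V\iota=0$, then the kernel of $G_1\to G_0$ is already MCM. So (1) and (2) hold when $\add G$ contains all MCM modules.

Conversely, assume (1) and (2). Let $s$ be the largest projective dimension of $\Hom_R(G,N)$ with $N$ MCM. For any such $N$, dualizing a free cover of $N^\vee$ gives an exact sequence $0\to N\to\omega^{\oplus b}\to N'\to0$ with $N'$ MCM. We obtain an exact sequence
\[
0\to\Hom_R(G,N)\to\Hom_R(G,\omega^{\oplus b})\to\Hom_R(G,N')\to\Ext^1_R(G,N)\to0.
\]
The second term is projective. The last term has finite length and is killed by $\iota$, so (2) applies to it. Therefore the first term has projective dimension at most $\max\{s-1,0\}$. This forces $s=0$, and so $N\in\add G$.
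\end{proof}

Suppose now that $R$ has prime characteristic $p$ and that $k$ is perfect. We write $F^e_*M$ for the restriction of scalars of $M$ along the $e$th power of Frobenius, and we set
\[
I_e=\{x\in R\mid \varphi(F^e_*x)\in\fm\text{ for all }\varphi\in\Hom_R(F^e_*R,R)\}.
\]
Strong $F$-regularity of $R$ means that $\bigcap_e I_e=0$. The $F$-signature is $s(R)=\lim_{e}\ell(R/I_e)/p^{ed}$, see \cite{HL,Tuc}. An algebra $B$ of finite type over a field of characteristic $0$ has \emph{strongly $F$-regular type} if it has a flat model, over a finitely generated subring of that field, all of whose closed fibers are strongly $F$-regular. We will use three known facts.
\begin{enumerate}
\item[(F1)] Over a strongly $F$-regular local ring, a divisorial ideal whose class is torsion is MCM \cite[Corollary~3.3]{PS}, \cite[Corollary~3.12]{DS}.
\item[(F2)] An algebra of strongly $F$-regular type has rational singularities \cite{Smi}.
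\item[(F3)] A $\mathbb{Q}$-Gorenstein algebra of strongly $F$-regular type is log terminal \cite{HW}. Over a log terminal algebra of characteristic $0$, the divisorial ideal of a $\mathbb{Q}$-Cartier Weil divisor is MCM \cite[Corollary~5.25]{KM}.
\end{enumerate}

\section{Main results}

\begin{theorem}\label{torsion}
Let $R$ be a complete Cohen-Macaulay local ring of finite Cohen-Macaulay type and even dimension $d\geq2$. Let $G$ be the direct sum of the indecomposable MCM modules, one from each isomorphism class. Then $\rank(G)[K]=0$ in $\Cl(R)$. In particular, $R$ is $\mathbb{Q}$-Gorenstein.
\end{theorem}

\begin{proof}
By Lemma~\ref{duality} the modules $G$ and $\Omega^{d-2}(G^*)$ are stably isomorphic. Passing to a syzygy of a torsion-free module changes the sign of $c$, so
\[
c(G)=(-1)^{d-2}c(G^*)=-c(G).
\]
Canonical duality also permutes the indecomposable MCM modules, so $G^\vee\cong G$. Now \eqref{classes} gives $\rank(G)[K]=2c(G)=0$.
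\end{proof}

To make use of Theorem~\ref{torsion} we must know that the modules $R(jK)$ are MCM. This brings us to the question of Eisenbud and Herzog. Huneke and Leuschke studied that question by means of Frobenius, under additional hypotheses, in the article that named the $F$-signature \cite{HL}, building on \cite{SVdB}. Related results on surfaces and on standard graded rings are in \cite{DITV}. The point of the next proof is that a summand of $F^e_*R$ need not be free in order to produce splittings. If its rank is prime to $p$, the classical splitting by the trace is available.

\begin{theorem}\label{Fregular}
Let $(R,\fm,k)$ be a complete Cohen-Macaulay local ring of prime characteristic $p$ and dimension $d\geq2$, with $k$ algebraically closed. Suppose that $G$ is an MCM module of rank $g$ such that $\add G$ contains every MCM module, and that no indecomposable summand of $G$ has rank divisible by $p$. Then $R$ is strongly $F$-regular.

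More precisely, let $y_1,\ldots,y_d$ be a system of parameters such that multiplication by each $y_i$ on $G$ factors through a free module, and put $h=\ell(R/(y_1,\ldots,y_d))$. Then
\[
s(R)\geq\frac{1}{d!\,(gh)^{2d}}.
\]
\end{theorem}

\begin{proof}
Such parameters exist because $G$ is locally free on the punctured spectrum. Let $A=k[[y_1,\ldots,y_d]]$, with maximal ideal $\mathfrak a$. Then $R$ is free of rank $h$ over $A$. Fix $q=p^e$. We claim that
\begin{equation}\label{deep}
I_e\cap A\subseteq\mathfrak a^{\lceil q/(gh)^2\rceil}.
\end{equation}

The module $F=F^e_*R$ is MCM of rank $q^d$. Hence there is an indecomposable summand $M$ of $G$ and a split surjection $(\pi_1,\ldots,\pi_a)\colon F\to M^{\oplus a}$ with $a\geq q^d/g$. If $M$ is not free, let $H(N)$ be the quotient of $\Hom_R(M,N)$ by the maps that factor through a free module. If $M=R$, let $H(N)=\Hom_R(R,N)\otimes_Rk$. In both cases $H$ is a half exact functor annihilated by $y_1,\ldots,y_d$. For $N$ of finite length we have
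\[
\ell(H(N))\leq\mu(M)\ell(N)\leq gh\,\ell(N).
\]
The ring $\End_R(M)$ is local with residue field $k$. Sending $\alpha\colon M\to F$ to the residues of $\pi_1\alpha,\ldots,\pi_a\alpha$ defines a surjection $\rho\colon H(F)\to k^a$.

Let $x\in I_e\cap A$ be nonzero, of $\mathfrak a$-adic order $m$. For $z\in R$ let $\theta_z$ denote multiplication by $F^e_*z$ on $F$. We show that $\rho$ vanishes on the image of $H(\theta_x)$. If it does not, then $\pi_i\theta_x\alpha$ is an automorphism of $M$ for some $i$ and $\alpha$. So there is a map $\beta\colon F\to M$ with $\beta\theta_x\alpha=\operatorname{id}_M$. Since $R$ is normal, endomorphisms of $M$ have their traces in $R$. The formula
\[
\varphi(F^e_*z)=\frac{\operatorname{tr}(\beta\theta_z\alpha)}{\rank M}
\]
therefore defines an $R$-linear map $F\to R$ with $\varphi(F^e_*x)=1$. This contradicts $x\in I_e$.

By half exactness, the cokernel of $H(\theta_x)$ embeds in $H(F^e_*(R/xR))$. Thus
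\[
a\leq\ell\big(H(F^e_*(R/xR))\big),
\]
and in particular $m\geq1$. After a $k$-linear change of the $y_i$ we may assume that $A/(x,y_2,\ldots,y_d)$ has length $m$. Then $y_2,\ldots,y_d$ is a regular sequence on $F^e_*(R/xR)$. If $y_i$ is a nonzerodivisor on a module $N$, then $H(N)\to H(N/y_iN)$ is injective, because $y_i$ annihilates $H(N)$. Applying this $d-1$ times gives
\[
\frac{q^d}{g}\leq a\leq gh\,\ell\big(R/(x,y_2^q,\ldots,y_d^q)\big)=gh^2mq^{d-1}.
\]
This proves \eqref{deep}.

It follows that $\bigcap_eI_e$ meets $A$ in zero. As $R$ is a domain that is finite over $A$, we get $\bigcap_eI_e=0$. Finally, $\ell(R/I_e)\geq\ell(A/(I_e\cap A))\geq q^d/(d!\,(gh)^{2d})$.
\end{proof}

The hypothesis on ranks cannot be dropped. In characteristic $2$, $3$ or $5$ the rational double point $x^2+y^3+z^5=0$ has finite Cohen-Macaulay type \cite{AV}, but it is not $F$-pure. The hypothesis does hold for reductions from characteristic $0$, and this gives Theorem~\ref{B}.

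\begin{corollary}\label{rational}
Let $(R,\fm,k)$ be as in Theorem~\ref{B}. Then $R\cong\widehat{B_\fn}$, where $B$ is a finitely generated $k$-algebra of strongly $F$-regular type and $\fn$ is a maximal ideal. The $F$-signatures of the reductions of $B_\fn$ have a positive lower bound, and $R$ has rational singularities. If $R$ is $\mathbb{Q}$-Gorenstein, then $R(jK)$ is MCM for every $j\in\mathbb{Z}$.
\end{corollary}

\begin{proof}
A complete normal isolated singularity over $k$ is the completion of a variety at a closed point \cite[Theorem~3.8]{Art}. A module over the completion that is locally free on the punctured spectrum descends to the henselization \cite[Th\'eor\`eme~3]{Elk}. After passing to an \'etale neighborhood we may therefore choose a normal Cohen-Macaulay domain $B$, smooth away from $\fn$, with $R\cong\widehat{B_\fn}$. We may also choose MCM $B$-modules $M_0=B,M_1,\ldots,M_n$, among them a canonical module, whose completions are the distinct indecomposable MCM $R$-modules.

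Put $G=\bigoplus M_i$, $g=\rank G$ and $\Lambda=\End_B(G)$. Let $\fr\subseteq\Lambda$ be the preimage of the Jacobson radical of $\Lambda/\fn\Lambda$. Then $\Lambda/\fr\cong k^{n+1}$, with one simple module $V_i$ for each $M_i$. The projective dimension of $V_i$ can be computed after completion. By Lemma~\ref{criterion}, each $V_i$ has a finite projective resolution over $\Lambda$, which can be taken of length at most $2$ when $i\geq1$. After shrinking $\Spec B$, choose also $y_1,\ldots,y_d$ generating an $\fn$-primary ideal, of colength $h$ say, such that multiplication by each $y_i$ on $G$ factors through a free module.

Choose a model of all these data over a finitely generated subring $C\subseteq k$ in which $g!$ is invertible. Include the resolutions, the factorizations, the identities $B_C/\fn_C=C$ and $\Lambda_C/\fr_C=C^{n+1}$, and inclusions $\fr_C^{N}\subseteq\fn_C\Lambda_C\subseteq\fr_C$. By generic freeness we may invert one more element of $C$ and assume the following for each geometric closed point $t$ of $\Spec C$.
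\begin{enumerate}
\item The ring $B_t$ is normal, Cohen-Macaulay of dimension $d$, and smooth away from $\fn_t$. The module $G_t$ is MCM of rank $g$, and it has $B_t$ and a canonical module among its summands.
\item We have $\Lambda_t=\End_{B_t}(G_t)$, and the chosen resolutions specialize to projective resolutions of the $V_{i,t}$.
\item The ideal $(y_1,\ldots,y_d)B_t$ is $\fn_t$-primary of colength $h$.
\end{enumerate}

Let $R_t$ be the completion of $B_t$ at $\fn_t$. The ideal $\fr_t$ is nilpotent modulo $\fn_t\Lambda_t$, so the $V_{i,t}$ are all of the simple modules over $\Lambda_t\otimes R_t$. The global dimension of this algebra is the largest projective dimension of a simple module, and so it is finite. A module of finite length that is killed by the idempotent of $M_0$ is filtered by the $V_{i,t}$ with $i\geq1$. Both conditions of Lemma~\ref{criterion} thus hold, and every MCM $R_t$-module lies in $\add(G_t\otimes R_t)$.

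The characteristic of $R_t$ exceeds $g$. By Theorem~\ref{Fregular}, $R_t$ is strongly $F$-regular and $s(R_t)\geq 1/(d!\,(gh)^{2d})$. Strong $F$-regularity and $F$-signature are unaffected by completion and by passage from a finite ground field to its algebraic closure. Hence $B$ has strongly $F$-regular type, with the asserted bound, and it has rational singularities by (F2).

Suppose finally that $R$ is $\mathbb{Q}$-Gorenstein. Then so is $B$, since it is smooth away from $\fn$ and $\Cl(B_\fn)\to\Cl(R)$ is injective. The last assertion now follows from (F3).
\end{proof}

Ajit and Apsley \cite{AA} and Luo and Polstra \cite{LP} have recently shown that the reductions of a complex singularity of klt type have $F$-signatures bounded away from zero. The converse is also proved in \cite{AA}. For $k=\mathbb{C}$, Corollary~\ref{rational} therefore implies that $B_\fn$ is of klt type. We will not use this.

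We turn to the classification. Auslander and Reiten \cite{AR} obtained MCM modules over an invariant ring $S^H$, with $S$ regular and $H$ finite, from syzygies of equivariant $S$-modules that have no invariants. Step~2 below adapts their idea, and Step~3 is Herzog's argument from \cite{Her} in a graded form. The additional ingredient, needed because our covers may be singular, is the invariant introduced in Step~4.

\begin{theorem}\label{cover}
Let $(R,\fm,k)$ be a complete equicharacteristic Cohen-Macaulay local ring of finite Cohen-Macaulay type and dimension $d\geq3$, with $k$ algebraically closed. Suppose that $[K]$ has finite order $r\geq2$ and that $R(jK)$ is MCM for all $j$. Then $d=3$ and $R\cong k[[x^2,y^2,z^2,xy,xz,yz]]$.
\end{theorem}

\begin{proof}
\emph{Step 1: the canonical cover.} A generator of $R(rK)$ makes
\[
S=\bigoplus_{j=0}^{r-1}R(jK)
\]
a commutative $\mathbb{Z}/r$-graded ring with $S_0=R$. For $j\neq0$ the module $S_j$ is invertible on the punctured spectrum $U$ but is not free, so the ideal $S_jS_{-j}$ is $\fm$-primary. Hence $S$ is a complete local ring with maximal ideal $\fn=\fm\oplus\bigoplus_{j\neq0}S_j$ and residue field $k$. It is Cohen-Macaulay by hypothesis, and it is Gorenstein because $\Hom_R(S,\omega)\cong S$. We allow the characteristic to divide $r$.

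Let $N$ be a graded $S$-module. Over $U$, multiplication $S\otimes_RN_0\to N$ is an isomorphism. If $N$ has depth at least $2$, then $N=H^0(U,\widetilde N)$. So $N\mapsto N_0$ is fully faithful on graded modules of depth at least $2$.

Call $N$ \emph{admissible} if it has depth at least $2$ and $H^i_\fn(N)_0=0$ for all $i<d$. Since $H^i_\fn(N)_0=H^i_\fm(N_0)$, the $R$-module $N_0$ is then MCM. Finite Cohen-Macaulay type therefore gives the following statement.
\begin{itemize}
\item[$(*)$] Up to graded isomorphism there are finitely many indecomposable admissible modules. Hence there are finitely many admissible modules with at most a given number of generators.
\end{itemize}

Fix homogeneous minimal generators $x_1,\ldots,x_n$ of $\fn$, of degrees $a_1,\ldots,a_n\in\mathbb{Z}/r$. Let $n_0$ be the number of $i$ with $a_i=0$, and note that $n\geq d\geq3$.

\medskip
\emph{Step 2: we have $r=2$ and $n_0\leq1$.} Let $W$ be a graded $S$-module of finite length with $W_0=0$, and let $N$ be its minimal second syzygy. As $d\geq3$, we have $H^2_\fn(N)\cong W$, and $H^i_\fn(N)=0$ for all other $i<d$. Thus $N$ is admissible and determines $W$. Moreover $\mu(N)$ is bounded in terms of $\ell(W)$. By $(*)$ there are only finitely many such $W$ of each length.

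Form a bipartite multigraph with two vertices $j'$ and $j''$ for each nonzero $j\in\mathbb{Z}/r$. Whenever $j$ and $j+a_i$ are both nonzero, join $j'$ to $(j+a_i)''$ by an edge labelled $i$. Suppose that this graph has a cycle, where two parallel edges count as a cycle. Give one edge of the cycle a weight $\gamma\in k^\times$ and give its other edges weight $1$.

Define a graded $S/\fn^2$-module $W_\gamma$ as follows. Its basis is the set of vertices of the cycle, with $j'$ and $j''$ placed in degree $j$. If the edge labelled $i$ at $j'$ belongs to the cycle, then $x_i$ sends $j'$ to $(j+a_i)''$ times the weight of that edge. All other products are zero. The graded pieces of $W_\gamma/\fn W_\gamma$ and of $\fn W_\gamma$ have dimension at most $1$. A graded isomorphism can thus only rescale them, and so it preserves the alternating product of the weights around the cycle. The modules $W_\gamma$ are therefore pairwise nonisomorphic, which is a contradiction.

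So the graph is a forest. It has $2(r-1)$ vertices and $n(r-2)+n_0$ edges, whence
\[
(n-2)(r-2)+n_0\leq1.
\]
If $r\geq3$, this forces $r=n=3$ and $n_0=0$. Two of the $x_i$ then have the same degree $a\neq0$, and they give parallel edges from $a'$ to $(2a)''$. We conclude that $r=2$ and $n_0\leq1$.

\medskip
\emph{Step 3: the ring $S$ is a hypersurface.} Graded MCM $S$-modules are admissible, so finitely many of them are indecomposable. Since $S$ is Gorenstein, taking minimal syzygies permutes the nonfree indecomposable ones. Applying this to the summands of the $d$th syzygy of $k$ shows that the Betti numbers of $k$ over $S$ are bounded. A complete local ring with this property is a hypersurface \cite[Section~8.1]{Avr}. Thus either $S=k[[x_1,\ldots,x_d]]$, or $n=d+1$ and $S=k[[x_1,\ldots,x_n]]/(f)$. In the second case we may take $0\neq f\in(x_1,\ldots,x_n)^2$ to be homogeneous for the $\mathbb{Z}/2$-grading.

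\medskip
\emph{Step 4: an invariant of maps to $k$.} For $u\in\Hom_k(\fn/\fn^2,k)$, let $E_u$ be the ring $k[\varepsilon]/(\varepsilon^2)$, made into an $S$-algebra by $x_i\mapsto u(x_i)\varepsilon$. For an $S$-linear map $\lambda\colon X\to k$ put
\[
T(\lambda)=\{u\mid\lambda\text{ lifts to an $S$-linear map }X\to E_u\}.
\]
This set is unchanged if $\lambda$ is rescaled, composed with an isomorphism onto $X$, or extended by zero to the direct sum of $X$ and a free module. Suppose that $X=\coker\delta$ for a matrix $\delta$ with entries in $\fn$. View $\lambda$ as a row vector, and let $u(\delta)$ be the result of applying $u$ to the entries of $\delta$. Then
\begin{equation}\label{T}
T(\lambda)=\{u\mid\lambda\,u(\delta)=0\}.
\end{equation}

We claim the following. \emph{If $X$ is admissible and $H^{d-1}_\fn(X)=0$, then only finitely many sets $T(\lambda)$ arise from nonzero maps $\lambda\colon X\to k$ that vanish on $X_0$.}

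Such a map is homogeneous when $k$ is placed in degree $1$. Let $Q=\ker\lambda$, and choose an exact sequence $0\to N\to L\to Q\to0$ in which $L$ is a minimal graded free cover. We have $H^0_\fn(Q)=0$, the module $H^1_\fn(Q)=k$ lies in degree $1$, and $H^i_\fn(Q)=H^i_\fn(X)$ for $i\geq2$. Since $H^i_\fn(N)\cong H^{i-1}_\fn(Q)$ for $i<d$, the module $N$ is admissible. Its number of generators is bounded in terms of Betti numbers of $X$ and $k$. By $(*)$, it suffices to show that $N$ determines $T(\lambda)$.

Suppose that $\lambda'$ gives $0\to N'\to L'\to Q'\to0$ with $N'\cong N$. We have $H^{d-1}_\fn(Q)=H^{d-1}_\fn(Q')=0$, so local duality gives $\Ext^1_S(Q,S)=\Ext^1_S(Q',S)=0$. The pushout of $L\leftarrow N\to L'$ is therefore isomorphic both to $Q\oplus L'$ and to $Q'\oplus L$. Taking sections over $U$ extends the isomorphism $Q\oplus L'\cong Q'\oplus L$ to an isomorphism $X\oplus L'\cong X\oplus L$. This carries the kernel of $(\lambda,0)$ onto the kernel of $(\lambda',0)$. Hence $T(\lambda)=T(\lambda')$, and the claim is proved.

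\medskip
\emph{Step 5: the ring $S$ is regular.} Suppose that $S=P/(f)$, where $P=k[[x_1,\ldots,x_n]]$, $n=d+1$, and $f$ has degree $b\in\mathbb{Z}/2$. Write $f=\sum x_iw_i$, with $w_i$ homogeneous of degree $b-a_i$ and without constant term. We use the Koszul matrix factorization of $f$. Let $\partial$ be the Koszul differential on $\bigwedge P^n$ with $\partial e_i=x_i$, and put
\[
\delta=\partial+\Big(\sum w_ie_i\Big)\wedge(-).
\]
Then $\delta^2$ is multiplication by $f$. So
\[
X=\coker\Big(\delta\colon{\textstyle\bigwedge^{\mathrm{even}}}P^n\to{\textstyle\bigwedge^{\mathrm{odd}}}P^n\Big)
\]
is an MCM $S$-module. If $|I|$ is $2m$ or $2m-1$, give the basis vector $e_I$ the degree $\sum_{i\in I}a_i-(m-1)b$. The displayed map then preserves degrees. Hence $X$ is graded, and $e_i$ has degree $a_i$.

Let $v\in k^n$ be nonzero, with $v_i=0$ whenever $a_i=0$. Define $\lambda_v\colon X\to k$ by $\lambda_v(e_i)=v_i$ and $\lambda_v(e_I)=0$ for $|I|\geq3$. This map vanishes on $X_0$. Identify $u$ with the vector $(u_i)=(u(x_i))$. In \eqref{T}, only the basis vectors $e_i\wedge e_j$ and $1$ give nontrivial equations, namely
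\[
u_iv_j-u_jv_i=0\quad\text{for all }i,j,\qquad\sum_i u(w_i)v_i=0.
\]
The first equations say that $u\in kv$. For $u=v$ the last one reads $f_2(v)=0$, where $f_2$ is the quadratic part of $f$. Thus $T(\lambda_v)=kv$ whenever $f_2(v)=0$.

The allowed vectors $v$ are the nonzero elements of a space of dimension $n-n_0\geq d\geq3$. Since $k$ is algebraically closed, $f_2$ vanishes on infinitely many lines in this space. This contradicts Step~4.

\medskip
\emph{Step 6: we have $d=3$.} Now $S=k[[x_1,\ldots,x_d]]$. The ideal $S_1S$ is $\fn$-primary by Step~1, so every $x_i$ has degree $1$. Hence $R=S_0$ is the second Veronese subring of $S$.

Suppose that $d\geq4$. The second syzygy $\coker(\partial\colon\bigwedge^3S^d\to\bigwedge^2S^d)$ of $k$ is generated in degree $0\in\mathbb{Z}/2$. Its only nonzero local cohomology below degree $d$ is $H^2_\fn=k$, which also lies in degree $0$. Let $X$ be this module with the two degrees interchanged. Then $X$ is admissible and $H^{d-1}_\fn(X)=0$. Any linearly independent $v,v'\in k^d$ define a map $\lambda=v\wedge v'\colon X\to k$ that vanishes on $X_0$. By \eqref{T},
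\[
T(\lambda)=\{u\mid u\wedge v\wedge v'=0\}=kv+kv'.
\]
Infinitely many planes occur, and this again contradicts Step~4. Therefore $d=3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Suppose that $R$ is $\mathbb{Q}$-Gorenstein. The modules $R(jK)$ are MCM, by Corollary~\ref{rational} in characteristic $0$ and by (F1) in prime characteristic. If $R$ is not Gorenstein, then Theorem~\ref{cover} shows that it is the Veronese ring of dimension $3$. If $R$ is Gorenstein, then it is a hypersurface by Herzog's theorem \cite{Her}, that is, by the argument of Step~3 with $S=R$. This proves (2). Part (1) follows from (2) and Theorem~\ref{torsion}.
\end{proof}

By Theorem~\ref{Fregular}, the assumption of strong $F$-regularity in Theorem~\ref{A} holds whenever $p$ does not divide the rank of any indecomposable MCM module. In characteristic $0$, a singular hypersurface has finite Cohen-Macaulay type exactly when it is simple \cite{BGS,Kno}. We thus obtain an explicit list.

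\begin{corollary}\label{list}
Let $(R,\fm,k)$ be a complete Cohen-Macaulay local ring of dimension $d\geq4$, with $k$ algebraically closed of characteristic $0$. Assume that $d$ is even, or that $R$ is normal and $\mathbb{Q}$-Gorenstein. Then $R$ has finite Cohen-Macaulay type if and only if it is regular or isomorphic to
\[
k[[x,y,z_2,\ldots,z_d]]/(f(x,y)+z_2^2+\cdots+z_d^2),
\]
where $f$ is one of
\[
x^2+y^{n+1}\ (n\geq1),\quad x^2y+y^{n-1}\ (n\geq4),\quad x^3+y^4,\quad x^3+xy^3,\quad x^3+y^5.
\]
\end{corollary}

For odd $d$ the proof of Theorem~\ref{torsion} gives only the relation $\rank(G)[K]=2c(G)$. The conclusion of that theorem does fail in odd dimensions, since the canonical class of the cubic scroll has infinite order. Theorems~\ref{A} and~\ref{B} show that any further example in characteristic $0$ must resemble the scroll: it is a rational singularity of odd dimension whose canonical class is not torsion. What remains of the classification problem is the following.

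\begin{question}\label{Q}
Let $(R,\fm,k)$ be a complete Cohen-Macaulay local ring of finite Cohen-Macaulay type and odd dimension $d\geq3$, with $k$ algebraically closed of characteristic $0$. If $[K]$ has infinite order in $\Cl(R)$, must $R$ be the completed cone over the cubic scroll?
\end{question}

\end{document}
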